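\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Sh}{\mathrm{Sh}}

\title{An optimal structure theorem for pseudo-segments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fox, Pach, and Suk showed that every finite collection of pseudo-segments can be divided into $K(\varepsilon)$ parts of nearly equal size so that, apart from an $\varepsilon$-fraction of the pairs of parts, the intersection graph between two parts is complete or empty. We determine the number of parts needed up to a constant factor: $K(\varepsilon)=\Theta(\varepsilon^{-4})$. The lower bound already holds for straight-line segments.
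\end{abstract}

\section{Introduction}

A \emph{curve} is a simple arc in the plane. All collections of curves are finite and in general position: no three curves share a point, no curve contains an endpoint of another, and every common point of two curves is a proper crossing. A collection is \emph{$t$-intersecting} if no two of its members cross more than $t$ times. The members of a $1$-intersecting collection are called \emph{pseudo-segments}.

In an \emph{equipartition}, the sizes of the parts differ by at most one. An ordered pair of distinct parts is \emph{homogeneous} if the intersection graph between them is complete or empty. All other ordered pairs of parts, including the diagonal ones, are \emph{exceptional}. Fox, Pach, and Suk \cite{FPS} proved that for every $\varepsilon>0$ there is a $K$ such that every collection of pseudo-segments has an equipartition into $K$ parts with at most $\varepsilon K^2$ exceptional pairs. Let $K(\varepsilon)$ denote the least such $K$. Their argument gives $K(\varepsilon)\le \exp\exp(O(\log^2(1/\varepsilon)))$.

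Our main result is the optimal quantitative form of their theorem.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every positive integer $K$, every collection of pseudo-segments has an equipartition into $K$ parts with at most $CK^{7/4}$ exceptional pairs.
\end{theorem}

The case $t=1$ of the next result shows that only the value of $C$ can be improved.

\begin{theorem}\label{lower}
For every $t\ge1$ there is $c_t>0$ such that, for every $K$, some $t$-intersecting collection has at least $c_tK^{2-1/(t+3)}$ exceptional pairs in each of its equipartitions into $K$ parts. For $t=1$, the curves can be taken to be straight-line segments.
\end{theorem}

\begin{corollary}
For $0<\varepsilon<1$, we have $K(\varepsilon)=\Theta(\varepsilon^{-4})$.
\end{corollary}

Partitions of this kind were first found for segments by Pach and Solymosi \cite{PS}, and then for semi-algebraic graphs by Alon et al.~\cite{APPRS}. In the semi-algebraic setting, a polynomial bound was obtained in \cite{FPS16}. Tidor and Yu \cite{TY} proved that $O(\varepsilon^{-d})$ parts, not necessarily of equal size, suffice for vertex sets in $\mathbb{R}^d$. As a segment has four parameters, Theorem \ref{main} says that pseudo-segments are no harder to partition than segments. This is so even though they have $2^{\Omega(n^{4/3})}$ intersection graphs on $n$ vertices \cite{FPSenum}, while segments have only $2^{O(n\log n)}$. Recently, Suk and Zhou \cite{SZ} gave a new proof of the theorem of \cite{FPS} and extended it to the parity of the number of crossings between $t$-intersecting curves.

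\smallskip

The proof of Theorem \ref{main} does not use the theorem of \cite{FPS}. Let $r$ be about $K^{1/4}$. In Section \ref{skel}, we draw $O(r^2)$ disjoint arcs, called gates, so that all crossings near an end of a curve are controlled by boundedly many gates. The construction follows the scheme of Chazelle's hierarchical cuttings \cite{Ch}. Section \ref{free} treats the curves that cross no gate. In Section \ref{bund}, we group the other curves into bundles, and show that two bundles form a homogeneous pair unless one of a few gates witnesses otherwise. The use of planar divisions and of parity for this purpose is related to the approach of \cite{SZ}. In Section \ref{thin}, we find a thin bundle in any large set of curves. The exponent $4$ comes from a theorem of Przytycki \cite{Pr}, which was applied to double grounded $x$-monotone curves in \cite{FPSenum}, combined with the sampling method of Clarkson and Shor \cite{CS}. In Section \ref{pf}, we assemble the partition by iterative reweighting, as in the work of Chazelle and Welzl \cite{CW} and Matou\v{s}ek \cite{Ma}. Theorem \ref{lower} is proved in Section \ref{low}.

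\section{Skeletons for pseudo-segments}\label{skel}

Until the end of Section \ref{pf}, $\mathcal{C}$ is a collection of $n$ pseudo-segments, and ``curve'' means a member of $\mathcal{C}$. After a homeomorphism of the plane, we may assume that the curves are polygonal. Implicit constants are absolute unless indicated by a subscript.

A \emph{skeleton} is a plane graph $H$ without isolated vertices, possibly with parallel edges, with the following properties. Its vertices lie on no curve, its edges avoid the endpoints and crossing points of the curves, and each edge meets each curve at most once, in a proper crossing.

The \emph{pieces} are the components of the sets $\alpha\setminus H$, for $\alpha\in\mathcal{C}$. A curve disjoint from $H$ is called \emph{free}, and is itself a piece. Every other piece is \emph{attached} to the one or two edges on which it ends. The \emph{length} of an edge, or of a subarc of a curve, is the number of curves that cross it. We call $H$ a \emph{$k$-skeleton} if all edges and all pieces have length at most $k$.

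The boundary of each face of $H$ consists of closed walks, and every edge occurs exactly twice in these \emph{boundary walks}. Let $M$ be the graph on the edges of $H$ in which two edges are adjacent if they are consecutive on a boundary walk. This is the simple graph underlying the medial graph of $H$, so it is planar and has maximum degree at most $4$. Two edges are \emph{near} each other if their distance in $M$ is at most $20$. Each edge is near at most $\Delta=4^{21}$ edges, including itself.

Let $\rho$ be a large absolute integer constant, to be specified in the proof of Theorem \ref{skeleton}.

\begin{definition}
A $k$-skeleton is \emph{tight} if the following hold.
\begin{enumerate}
\item[(T1)] No piece crosses more than $k^2/(4\rho n)$ free curves.
\item[(T2)] Let $P_1,P_2,P_3$ be pieces such that $P_2$ crosses or equals each of $P_1$ and $P_3$. If $P_1$ is attached to $g$ and $P_3$ is attached to $g'$, then $g$ is near $g'$.
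\end{enumerate}
\end{definition}

\begin{theorem}\label{skeleton}
If $r$ is a power of $\rho$ and $r\le n/4$, then there is a tight $(n/r)$-skeleton with $O(r^2)$ edges.
\end{theorem}

\subsection{Proof of Theorem \ref{skeleton}}

All edges will run very close to curves. A \emph{copy} of a piece is obtained by pushing it slightly to one side and trimming its ends, so that it avoids $H$ and crosses the same curves as the piece, once each.

\begin{lemma}\label{tighten}
If there is a $k$-skeleton with $N$ edges, then there is a tight one with at most $22(N+4\rho(n/k)^2)$ edges.
\end{lemma}

\begin{proof}
As long as some piece violates (T1), add a copy of it as an isolated edge. Each time, the number of free curves drops by more than $k^2/(4\rho n)$. We therefore reach a $k$-skeleton satisfying (T1) with $N_1\le N+4\rho(n/k)^2$ edges. Adding further edges cannot destroy (T1).

Suppose that (T2) fails. Then there is a simple path from $g$ to $g'$, inside a face, that runs along at most three pieces. Push it slightly to one side and add it to the skeleton as a path of at most three edges, subdividing $g$ and $g'$ at its ends. We can place a vertex at each turn so that every new edge crosses only curves that cross the corresponding piece, each at most once. So we again have a $k$-skeleton.

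To bound the number of such steps, let
$$\Phi=\sum_w\max(|w|-20,0)+40c,$$
where $w$ ranges over the boundary walks and $c$ is the number of components of the skeleton. Initially $\Phi\le 42N_1$. The two subdivisions increase $\Phi$ by at most $4$. The new path adds at most $6$ to the total length of the walks.

If both ends of the path lie on the same walk, that walk splits into two. Each has length at least $20$, as $g$ is not near $g'$, so $\Phi$ drops by at least $14$. Otherwise, the path joins two different walks of one face, which belong to different components. Then the sum increases by at most $26$ and $c$ drops by one, so again $\Phi$ drops by at least $14$. Hence each step decreases $\Phi$ by at least $10$ and adds at most $5$ edges. The process stops with at most $22N_1$ edges.
\end{proof}

We will need two known results.

\begin{lemma}[\cite{PT}, see also \cite{FPSenum}]\label{vc}
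In any intersection graph of pseudo-segments, the system of vertex neighborhoods has VC-dimension at most an absolute constant.
\end{lemma}

\begin{lemma}[\cite{HW}]\label{net}
Consider a set system of VC-dimension at most $d$ on a finite ground set, and let $0<\delta\le1/2$. With probability at least $1/2$, a sequence of $O_d(\delta^{-1}\log\delta^{-1})$ independent uniformly random elements hits every set that contains at least a $\delta$-fraction of the ground set.
\end{lemma}

\begin{lemma}\label{refine}
Let $4\rho\le k\le n$. If there is a tight $k$-skeleton with $N$ edges, then there is a $(k/\rho)$-skeleton with at most $O(\rho\log\rho)N+O_\rho((n/k)^2)$ edges, where the first implicit constant does not depend on $\rho$.
\end{lemma}

\begin{proof}
Put $k'=k/\rho$. For an edge $g$, let $\mathcal{P}_g$ be the set of pieces attached to $g$, so $|\mathcal{P}_g|\le2k$. Let $\gamma$ be a subarc of a piece, of length at least $k'/2$. By (T1), $\gamma$ crosses at most $k'/4$ free curves, so it crosses at least $k'/4$ attached pieces. By (T2), these are attached to at most $\Delta$ edges. Thus, $\gamma$ crosses at least $k'/(4\Delta)$ members of some $\mathcal{P}_g$.

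Pad each $\mathcal{P}_g$ to size $\lfloor 2k\rfloor$ with dummy elements. The sets of pieces crossed by the various arcs $\gamma$ form a system of bounded VC-dimension. This follows from Lemma \ref{vc}, after pushing subarcs of the same curve slightly apart. By Lemma \ref{net}, with probability at least $1/2$, a random sequence of $\nu=O(\rho\log\rho)$ elements of $\mathcal{P}_g$ contains a piece crossing each $\gamma$ that crosses at least $k'/(4\Delta)$ members of $\mathcal{P}_g$. Draw such a sequence conditioned on this event, independently for each $g$.

A given piece is drawn with probability $O(\nu/k)$, and two given pieces are both drawn with probability $O(\nu^2/k^2)$. There are fewer than $n^2$ crossings in total. Hence, for some outcome, the drawn pieces have total length $O(\nu n^2/k)$ and cross one another $O(\nu^2n^2/k^2)$ times.

Add copies of the drawn pieces to the skeleton, with vertices at their ends and mutual crossings. Then subdivide each edge of length $\ell$ into at most $1+2\ell/k'$ edges of length at most $k'$. The number of edges is now at most $(1+2\rho+\nu)N+O_\rho((n/k)^2)$.

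Suppose that a new piece has length greater than $k'\ge4$. Cut off its first and last crossing, obtaining an arc $\gamma$ of length at least $k'/2$. Then $\gamma$ crosses a drawn piece, so the new piece crosses the copy of that drawn piece. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{skeleton}]
The empty graph is an $n$-skeleton. Applying Lemmas \ref{tighten} and \ref{refine} alternately, we get tight $(n/\rho^j)$-skeletons with $N_j$ edges for all $\rho^j\le r$, where $N_0=O_\rho(1)$ and
$$N_{j+1}\le O(\rho\log\rho)N_j+O_\rho(\rho^{2j}).$$
Fix $\rho$ so large that the coefficient of $N_j$ is at most $\rho^2/2$. Then $N_j=O(\rho^{2j})$.
\end{proof}

\subsection{Gates and regions}

From now on, we fix $r$ and a skeleton as in Theorem \ref{skeleton}, and we orient every curve. Shorten each edge slightly at both ends without losing any crossing. We call the resulting pairwise disjoint arcs \emph{gates}, and identify them with the edges. There are $O(r^2)$ gates, and each is crossed by at most $n/r$ curves. In each gate, fix a closed subarc, its \emph{middle}, that has all crossings in its interior and contains neither end of the gate.

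Let $L$ be the graph on the gates in which distinct gates are adjacent if they are near each other. By (T2), the gates crossed by a curve, taken in order, form a walk in $L$.

\begin{lemma}[\cite{Fr}]\label{fred}
For every $p\ge1$, the edges of a planar graph with $v$ vertices can be divided among subgraphs, each with $O(p)$ vertices and $O(\sqrt p)$ boundary vertices, so that there are $O(v/\sqrt p)$ boundary vertices in all. Here a boundary vertex is one that lies in more than one subgraph.
\end{lemma}

A \emph{level} is a power of two $u$ with $1\le u\le\sqrt r$.

\begin{lemma}\label{regions}
For every level $u$, there is a set $B_u$ of $O(r^2/u)$ gates such that each component $R$ of $L-B_u$ has $O(u)$ neighbors in $L$, and $O(u^2n/r^2)$ curves have their first or last gate in $R$.
\end{lemma}

\begin{proof}
Let $\omega(g)$ be the number of curves whose first or last gate is $g$. Attach to each vertex $g$ of $M$ a pendant path with $1+\lfloor\omega(g)r^2/n\rfloor$ new vertices. The resulting graph is planar and has $O(r^2)$ vertices. Apply Lemma \ref{fred} with $p=u^2$. Mark a gate if it, or a vertex of its pendant path, is a boundary vertex. Let $B_u$ consist of all gates near a marked gate. Then $|B_u|=O(r^2/u)$.

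Two gates of $R$ that are adjacent in $L$ are joined by a path in $M$ with no marked gate. Therefore, $R$ and its pendant paths lie in a single subgraph $G$ of the division. This gives $\sum_{g\in R}\omega(g)=O(u^2n/r^2)$.

For each neighbor $g'$ of $R$, there is a walk in $M$ of length at most $40$ that goes from $R$ through $g'$ to a marked gate. The first marked gate on this walk, or its pendant path, contains a boundary vertex of $G$. So $g'$ is within bounded distance of one of $O(u)$ gates.
\end{proof}

We call the gates in $B_u$ the \emph{stations} of level $u$, and the components of $L-B_u$ the \emph{regions} of level $u$.

\section{Proof of Theorem \ref{main} -- the free curves}\label{free}

The free curves rarely cross one another, so we can handle them with the following separator theorem of Fox and Pach.

\begin{lemma}[\cite{FP}]\label{sep}
A collection $V$ of at least two curves with $x$ crossings has a partition $V=V_0\cup V_1\cup V_2$ with $|V_0|=O(\sqrt x)$ and $|V_1|,|V_2|\le2|V|/3$ such that no curve of $V_1$ crosses a curve of $V_2$.
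\end{lemma}

\begin{lemma}\label{groups}
The free curves can be divided into $O(r^3)$ groups with the following properties.
\begin{enumerate}
\item[(a)] Each group has a set $\Gamma$ of at most $\Delta$ gates such that every non-free curve that crosses a member of the group also crosses a gate of $\Gamma$.
\item[(b)] Only $O(n^2/r)$ ordered pairs of free curves lie in two groups, possibly equal, that have a crossing between them.
\end{enumerate}
\end{lemma}

\begin{proof}
Starting with the set of all free curves, apply Lemma \ref{sep} recursively to each set $V$ with $|V|>n/r$. By (T1), we have $|V_0|=O(\sqrt{|V|n}/r)$. The sets $V_0$ and the final unsplit sets, which we call \emph{cells}, partition the free curves.

For each $i\ge0$, the sets $V$ with $(3/2)^in/r<|V|\le(3/2)^{i+1}n/r$ are pairwise disjoint. So there are $O(r)$ cells. The sets at depth $i$ of the recursion are pairwise disjoint and have size at most $(2/3)^in$, so $\sum_V|V|^{3/2}=O(n^{3/2})$. If there is a crossing between two cells, then either they are the same unsplit set, or one is some $V_0$ and the other lies in the corresponding $V$. The number of ordered pairs of curves in such pairs of cells is at most
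$$n^2/r+2\sum_V|V_0||V|=O(n^2/r).$$

If a free curve $\beta$ crosses a non-free curve, choose a gate $g(\beta)$ to which some piece crossing $\beta$ is attached. By (T2), every non-free curve that crosses $\beta$ crosses a gate near $g(\beta)$. Divide each cell into groups according to $g(\beta)$, with one more group, having $\Gamma=\emptyset$, for the curves where it is undefined.
\end{proof}

\section{Bundles of pseudo-segments}\label{bund}

Fix a level $u$, and let $\alpha$ be a non-free curve. If $\alpha$ crosses at least two stations, its \emph{core} is the subarc between the first and the last of them, and the two remaining closed subarcs are its \emph{tails}. If $\alpha$ crosses exactly one station, it consists of two tails meeting there. If it crosses none, it is a single tail.

The gates other than stations that are crossed by a tail form a walk in $L-B_u$, so they lie in one region. The \emph{address} of $\alpha$ records its first and last station and the region of each tail, as far as these exist. Note that each region in the address contains the first or the last gate of $\alpha$. If a tail ends on a station, its region contains a gate near that station. Hence there are $O(1)$ addresses with a given first and last station.

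\subsection{Corridors}

The next lemma says that cores with the same address behave like pseudolines.

\begin{lemma}\label{corr}
The curves that have a core, with first station $e$ and last station $e'$, can be divided into $O(1)$ linearly ordered sets, called \emph{corridors}, on each of which the address is constant. Moreover, for each corridor we can assign a sign $\sigma_\alpha(p)\in\{+,-\}$ to each of its curves $\alpha$ and each point $p$ outside its cores and the middles of $e,e'$, so that the following hold.
\begin{enumerate}
\item[(i)] A path in general position that avoids the middles of $e$ and $e'$ crosses the cores of $\alpha$ and $\alpha'$ an odd number of times in total if and only if $\sigma_\alpha$ and $\sigma_{\alpha'}$ disagree at exactly one of its ends.
\item[(ii)] For any two points $p,q$, either all curves with signs $(+,-)$ at $(p,q)$ precede all curves with signs $(-,+)$, or vice versa.
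\end{enumerate}
\end{lemma}

\begin{proof}
Fix the address, the side on which the cores leave $e$, and the side on which they reach $e'$. Regard the plane as part of the sphere, and cut the sphere along the middles of $e$ and $e'$. This gives an annulus. Its universal cover is the strip $[0,1]\times\mathbb{R}$, with the vertical translations by integers as deck transformations. We may assume that the two chosen sides lift to the translates of $\{0\}\times(0,1/2)$ and of $\{1\}\times(0,1/2)$. Lift the core of each $\alpha$ to an arc $\tilde\alpha$ that starts in $\{0\}\times(0,1/2)$. It ends in $\{1\}\times(w,w+1/2)$ for some integer $w=w(\alpha)$.

If $w(\alpha)\ge w(\beta)+3$, then $\tilde\alpha$ crosses both $\tilde\beta+1$ and $\tilde\beta+2$, so $\alpha$ crosses $\beta$ twice. Thus $w$ takes at most three values. A corridor consists of the curves with one value of $w$, ordered by the height at which their lifts start.

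Let $\alpha,\beta$ belong to one corridor and let $j\ge1$. The arc $\tilde\alpha+j$ starts and ends above $\tilde\beta$ and crosses it at most once, so it lies entirely above $\tilde\beta$. Consequently, a point $p$ has at most one lift $\tilde p$ that lies above some $\tilde\alpha$ and below some $\tilde\beta$. If $\tilde p$ exists, let $\sigma_\alpha(p)$ be $+$ or $-$ according to whether $\tilde\alpha$ passes above or below $\tilde p$. Otherwise, let all signs at $p$ be $+$.

The number of lifts of $p$ between $\tilde\alpha$ and $\tilde\alpha'$ is $1$ if $\sigma_\alpha(p)\ne\sigma_{\alpha'}(p)$, and $0$ otherwise. As $p$ moves, this number changes exactly when $p$ crosses one of the two cores. This proves (i).

For (ii), we may assume that both sign patterns occur, so $\tilde p$ and $\tilde q$ exist. Prolong the lifts beyond the strip so that every two cross exactly once. Every pseudoline arrangement is isomorphic to a wiring diagram \cite{Go}, so we may assume that the lifts are $x$-monotone, with the same initial order. Say $\tilde p$ is to the left of $\tilde q$. A lift with signs $(+,-)$ and a lift with signs $(-,+)$ cross between these two points. They do not cross earlier, so the former starts above the latter.
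\end{proof}

\subsection{A criterion for homogeneity}

A \emph{bundle} of level $u$ is a nonempty set $X$ of non-free curves with a common address which, if they have cores, lie in one corridor. An end $p$ of a gate \emph{splits} $X$ if the curves of $X$ have cores and do not all have the same sign at $p$. We associate three sets of gates with $X$.
\begin{itemize}
\item $W(X)$ consists of all gates that are near a station in the address, or near a gate of a region in the address.
\item $\Gamma(X)$ is obtained from $W(X)$ by deleting all but one gate of each region in the address. It contains the stations in the address and the neighbors of these regions. By Lemma \ref{regions}, $|\Gamma(X)|=O(u)$.
\item The \emph{shadow} $\Sh(X)$ consists of $W(X)$, the gates crossed by all curves of $X$, and the gates with an end that splits $X$.
\end{itemize}

\begin{lemma}\label{shadow}
Every gate crossed by a curve of $X$ lies in $\Sh(X)$. Every non-free curve that crosses a tail of a curve of $X$ crosses a gate of $W(X)$.
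\end{lemma}

\begin{proof}
Suppose that $g\notin W(X)$ is crossed by $\alpha\in X$ but not by $\alpha'\in X$. Then $g$ meets no tail and is not a station in the address. So it crosses the cores of $\alpha$ and $\alpha'$ once in total, and by Lemma \ref{corr}(i), one of its ends splits $X$.

Each piece of a tail is attached to a station in the address or to a gate of a region in the address. So the second assertion follows from (T2).
\end{proof}

\begin{lemma}\label{crit}
Let $X$ and $Y$ be disjoint bundles, possibly of different levels. If $\Gamma(X)\cap\Sh(Y)=\Gamma(Y)\cap\Sh(X)=\emptyset$, then the intersection graph between $X$ and $Y$ is complete or empty.
\end{lemma}

\begin{proof}
We first show that no $\alpha\in X$ crosses a gate of $W(Y)$. Suppose that it does. By Lemma \ref{shadow}, $\alpha$ crosses no gate of $\Gamma(Y)$. Its gates form a walk in $L$, so they all lie in one region $R'$ of the address of $Y$. We have $R'\subset\Sh(Y)$, so $R'$ is disjoint from $\Gamma(X)$. Hence the first gate of $\alpha$ is not a station in the address of $X$, and it lies in a region $R$ of that address. Now $R\subset\Sh(X)$ is connected, meets $R'$, and avoids the neighbors of $R'$. Therefore $R\subset R'$. But $R$ contains a gate of $\Gamma(X)$, a contradiction.

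By symmetry, no curve of $Y$ crosses a gate of $W(X)$. By Lemma \ref{shadow}, all crossings between $X$ and $Y$ are crossings of two cores. So we may assume that both bundles have cores.

Let $\alpha,\alpha'\in X$ and $\beta\in Y$. The first and last stations of $\beta$ are not in $\Sh(X)$. Thus they differ from the stations in the address of $X$, they are not crossed by $\alpha$ or $\alpha'$, and their ends do not split $X$. By Lemma \ref{corr}(i), $\sigma_\alpha$ and $\sigma_{\alpha'}$ agree at every point of these two stations. In particular, they agree at both ends of the core of $\beta$. This core avoids the stations in the address of $X$, so it crosses the cores of $\alpha$ and $\alpha'$ an even number of times in total. Hence $\beta$ crosses $\alpha$ if and only if it crosses $\alpha'$. The same holds with $X$ and $Y$ interchanged, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{main} -- finding a thin bundle}\label{thin}

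In this section, we show that every large set of non-free curves contains a bundle that is split by few gate ends.

\subsection{Counting sign patterns}

\begin{lemma}[{\cite[Theorem 1.2]{Pr}}]\label{prz}
On a sphere with $P\ge3$ punctures, a set of pairwise non-homotopic essential simple arcs between punctures, any two of which intersect at most once, has at most $2(P-2)(P-1)$ members.
\end{lemma}

Fix a level $u$. For a set $S$ of gate ends, call two curves with cores \emph{$S$-equivalent} if they lie in the same corridor and have the same sign at each point of $S$.

\begin{lemma}\label{count}
Let $D\ge2$, and let $S$ be a nonempty set of gate ends. The curves that cross at least two and at most $D$ stations fall into $O(|B_u|^2+D^2|S|^2)$ classes of $S$-equivalence.
\end{lemma}

\begin{proof}
Pick one curve from each class. Select each station independently with probability $1/D$, and let $J$ be the number of selected stations. A picked curve \emph{survives} if its first and last stations are selected, and no other station that it crosses is selected. This has probability at least $D^{-2}(1-1/D)^D\ge1/(4D^2)$.

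Contract the middle of each selected station to a point. Puncture the sphere at these $J$ points and at the points of $S$. The cores of the survivors become simple arcs joining distinct punctures, and any two intersect at most once. By Lemma \ref{prz}, they represent $O((J+|S|)^2)$ homotopy classes.

Suppose that two survivors from one corridor give homotopic arcs. Together, these arcs form a closed curve that is contractible in the complement of $S$. So every path in general position between two points of $S$ crosses it an even number of times. By Lemma \ref{corr}(i), the signs of the two survivors agree at all points of $S$ or at none. They are not $S$-equivalent, so they agree at none. Thus a homotopy class contains at most two survivors from each corridor. It also determines the two end stations, so it contains $O(1)$ survivors.

Taking expectations, the number of classes is at most
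$$O(D^2)\,\mathbb{E}(J^2+|S|^2)=O(|B_u|^2+D|B_u|+D^2|S|^2)=O(|B_u|^2+D^2|S|^2).\qedhere$$
\end{proof}

\subsection{Thin bundles}

For $1/r\le\lambda\le1$, let $u(\lambda)$ be the largest power of two not exceeding $\min(\lambda^{-3/4},\sqrt r)$. Put $m(\lambda)=\lceil u(\lambda)\lambda^{3/2}r\rceil$. The number being rounded up is at least $1/2$. Writing $u=u(\lambda)$ and $m=m(\lambda)$, we have
\begin{equation}\label{par}
\frac1{u^2}\le4\lambda,\qquad m\le2u\lambda^{3/2}r,\qquad \frac1m\le\frac{2}{\lambda^{3/4}r}+\frac{2}{(\lambda r)^{3/2}}.
\end{equation}

\begin{lemma}\label{key}
There is an absolute constant $C_0\ge4$ with the following property. Let $s\le2n/(C_0r^4)$ be a positive integer, let $A$ be a set of $\lambda n\ge n/r$ non-free curves, and let $\pi$ be a probability distribution on the gate ends. Then $A$ contains a bundle of level $u(\lambda)$ and size $s$ that is split by a $\pi$-random point with probability at most $6/m(\lambda)$.
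\end{lemma}

\begin{proof}
Write $u=u(\lambda)$ and $m=m(\lambda)$. The stations of level $u$ are crossed $O(nr/u)$ times in total. So there is $D=O(r/(u\lambda))$, with $D\ge2$, such that at least half of the curves of $A$ cross at most $D$ stations. We distinguish two cases.

\medskip

\noindent\emph{Case 1.} At least $|A|/4$ curves of $A$ cross at most one station. These curves have $O(r^2)$ possible addresses, so $\Omega(n/r^3)$ of them share an address. If $C_0$ is large, we can take $s$ of those. They form a bundle that no point splits.

\medskip

\noindent\emph{Case 2.} The set $A'\subset A$ of curves that cross at least two and at most $D$ stations has size at least $|A|/4$. By Lemma \ref{count} and (\ref{par}), for every nonempty $S$ with $|S|\le2m$, the number of $S$-equivalence classes in $A'$ is
$$O(r^4/u^2+D^2m^2)=O(\lambda r^4).$$
We also have $|A'|/s\ge C_0\lambda r^4/8$. So, if $C_0$ is large, the number of classes is at most $T=|A'|/(2s)$.

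Let $p_1,\ldots,p_{2m}$ be independent $\pi$-random points, and let $T_j$ be the number of $\{p_1,\ldots,p_j\}$-equivalence classes in $A'$. Since $T_m\le\cdots\le T_{2m}\le T$, we can fix $j$ with $m\le j<2m$ and $\mathbb{E}(T_{j+1}-T_j)\le T/m$. Note that $T_{j+1}-T_j$ is the number of $\{p_1,\ldots,p_j\}$-classes split by $p_{j+1}$.

Cut each $\{p_1,\ldots,p_j\}$-class, in the order of its corridor, into \emph{blocks} of $s$ consecutive curves, discarding fewer than $s$ curves. There are at least $|A'|/s-T=T$ blocks, and each is a bundle.

For $i\le j+1$, say that $\alpha\in A'$ is \emph{flanked at $i$} if its corridor contains two curves $\alpha^-<\alpha<\alpha^+$ of $A'$ whose signs on $p_1,\ldots,p_{j+1}$ differ from those of $\alpha$ exactly in position $i$. A curve cannot be flanked at two indices $i,i'$ at which it has the same sign. Otherwise, each of the patterns $(+,-)$ and $(-,+)$ at $(p_i,p_{i'})$ would occur both before and after it, contrary to Lemma \ref{corr}(ii). Hence every curve is flanked at no more than two indices. By symmetry, the expected number of curves flanked at $j+1$ is at most $2|A'|/(j+1)$.

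Consider a class split by $p_{j+1}$. Let $I^+$ and $I^-$ be the shortest intervals of the class that contain all of its curves with sign $+$ and $-$ at $p_{j+1}$, respectively. Every curve in $I^+\cap I^-$ is flanked at $j+1$. A block split by $p_{j+1}$ meets both intervals, and at most two blocks meet both without being contained in $I^+\cap I^-$. It follows that the expected total number of blocks split by $p_{j+1}$ is at most
$$\frac{2T}{m}+\frac{2|A'|}{s(j+1)}\le\frac{6T}{m}.$$
Fix $p_1,\ldots,p_j$ for which the conditional expectation is at most $6T/m$. One of the at least $T$ blocks is then split by $p_{j+1}$ with probability at most $6/m$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf}

We may assume that $K\ge C_0$, by taking $C$ large. We may also assume that $n>K$, as otherwise we can use parts of size at most one. Let $r$ be the largest power of $\rho$ with $C_0r^4\le K$. Then $K=\Theta(r^4)$ and $r\le n/4$, so Sections \ref{skel}--\ref{thin} apply. We must find an equipartition with $O(K^2/r)$ exceptional pairs.

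Fix a list of $K$ part sizes, each equal to $\lfloor n/K\rfloor$ or $\lceil n/K\rceil$, with sum $n$. All of them lie between $n/(2K)$ and $s=\lceil n/K\rceil\le2n/K$. We form the parts one at a time, always using the next size on the list.

First, as long as a group from Lemma \ref{groups} has at least $s$ unused curves, we take a part from it. We call such a part $Y$ \emph{free}, and write $\Gamma(Y)$ for the set of gates of its group. This leaves $O(r^3s)=O(n/r)$ free curves unused.

Next, we form bundles $X_1,X_2,\ldots$ as long as at least $n/r$ non-free curves are unused. Suppose that $\lambda_in$ of them are unused before step $i$. Give each gate end weight $2^z$, where $z$ is the number of earlier bundles that it splits. Apply Lemma \ref{key} to the unused non-free curves, with $\pi$ proportional to these weights. Let $X_i$ be a subset of the resulting bundle of the required size.

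Finally, we distribute the remaining $O(n/r)$ curves arbitrarily among the remaining $O(K/r)$ parts, which we call \emph{leftover} parts.

The numbers $\lambda_i$ lie in $[1/r,1]$, and consecutive ones differ by at least $1/(2K)$. So, for every nonnegative decreasing function $f$, we have $\sum_if(\lambda_i)\le f(1/r)+2K\int_{1/r}^1f$. Together with $u(\lambda)\le\lambda^{-3/4}$ and (\ref{par}), this yields
\begin{equation}\label{sums}
\sum_iu(\lambda_i)=O(K)\qquad\textnormal{and}\qquad\sum_i\frac1{m(\lambda_i)}=O(K/r).
\end{equation}

We claim that every gate $g$ lies in the shadow of $O(K/r)$ of the bundles $X_i$. The total weight starts at $O(r^2)$, and step $i$ multiplies it by at most $1+6/m(\lambda_i)$. By (\ref{sums}), each end of $g$ therefore splits $O(1+\log r+K/r)=O(K/r)$ bundles. If $g\in\Sh(X_i)$ for any other reason, then one of the following holds.
\begin{enumerate}
\item Every curve of $X_i$ crosses a gate near $g$. There are at most $\Delta n/r$ such curves.
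\item Every curve of $X_i$ has its first or last gate in a region that contains a gate near $g$. There are at most $\Delta$ such regions on each level. By Lemma \ref{regions}, the number of such curves, summed over all levels $u$, is $\sum_uO(u^2n/r^2)=O(n/r)$.
\end{enumerate}
The bundles are disjoint and have size at least $n/(2K)$, so the claim follows.

It remains to count the exceptional pairs. There are $O(K^2/r)$ pairs that are diagonal or involve a leftover part. By Lemma \ref{groups}(b), there are $O(n^2/r)/(n/2K)^2=O(K^2/r)$ pairs of free parts with a crossing between them.

Every other exceptional pair consists, in some order, of a bundle $X$ and a part $Y$ with $\Gamma(Y)\cap\Sh(X)\ne\emptyset$. For two bundles, this is Lemma \ref{crit}. For a bundle and a free part, it follows from Lemmas \ref{groups}(a) and \ref{shadow}. By the claim and (\ref{sums}), the number of these pairs is at most
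$$O(K/r)\sum_Y|\Gamma(Y)|=O(K/r)\Big(K+\sum_iu(\lambda_i)\Big)=O(K^2/r),$$
where $Y$ ranges over the free parts and the bundles. This completes the proof. $\hfill\square$

\section{Proof of Theorem \ref{lower}}\label{low}

The example is a geometric version of the grid constructions used for such lower bounds in \cite{FPSvc,TY}. Put $d=t+3$, and let $q\ge2(2K)^{1/d}$ be an integer. For each vector $(i_0,\ldots,i_{t+2})\in\{1,\ldots,q\}^d$, let $f$ be the polynomial of degree at most $t$ with $f(j)=i_j$ for $0\le j\le t$. Take the graph of $f$ over the interval $[-i_{t+1},\,t+i_{t+2}]$ as a red curve.

For each coordinate $j$ and each $x\in\{3/2,5/2,\ldots,q-1/2\}$, there is a vertical segment that meets exactly the red curves with $i_j>x$. For $j\le t$, take a long segment going up from the point $(j,x)$. For $j=t+1$ and $j=t+2$, take a long segment with abscissa $-x$ and $t+x$, respectively. Take $q^{d-1}$ blue copies of each of these segments.

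Shift the blue segments slightly so that they are disjoint, and perturb the polynomials and their intervals generically. We obtain a $t$-intersecting collection of $n$ curves, where $K\le n\le(d+1)q^d$. For $t=1$, all curves are straight-line segments.

Consider an equipartition into $K$ parts, each of size at most $2n/K$. At least half of the red curves lie in parts with at least $q^d/(2K)$ red curves, so there are $\Omega_t(K)$ such parts. Each of them contains two red curves whose vectors differ in some coordinate by at least
$$\frac{q}{(2K)^{1/d}}-1\ge\frac{q}{2(2K)^{1/d}}.$$
Hence $\Omega_t(q^d/K^{1/d})$ blue curves cross exactly one of these two. They occupy $\Omega_t(K^{1-1/d})$ parts, each of which forms an exceptional pair with the given part. In total, there are $\Omega_t(K^{2-1/d})$ exceptional pairs. $\hfill\square$

\section{Concluding remarks}

Theorem \ref{lower} shows that $t$-intersecting curves require $\Omega_t(\varepsilon^{-(t+3)})$ parts. We have proved a matching upper bound only for $t=1$. Przytycki \cite{Pr} showed that a sphere with $P$ punctures carries $O_t(P^{t+1})$ non-homotopic essential simple arcs that pairwise intersect at most $t$ times, which suggests that $t+3$ is the right exponent in general. However, Lemma \ref{corr}(ii) is specific to $t=1$. So is the fact, used in Lemmas \ref{shadow} and \ref{crit}, that the parity of the number of crossings decides whether two arcs meet. For the same reason, our argument does not cover curves that touch without crossing.

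\end{document}
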